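\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\calL}{\mathcal L}
\newcommand{\PSH}{\operatorname{PSH}}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\cl}{\overline}
\newcommand{\ddc}{dd^c}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title[Regular measures and mass density]{Regular measures and mass density in $\C^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
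We characterize the measures that are regular in the sense of Stahl and Totik, and the Bernstein--Markov measures on pluriregular compact sets in $\C^n$, by the masses of small balls. A measure is regular if and only if the capacity of the set of centers of $r$-balls with mass at least $r^{2n+1}$ tends to the capacity of the support as $r\to0$. Thus the sufficient criterion $\Lambda^*$ of Stahl and Totik is also necessary. We prove the conjecture of Erd\H{o}s on regular bounded weights on an interval, and extend it to $L^p$ densities and to several variables. The centers may be restricted to the support under a weak thickness assumption, but not in general. We also show that regularity for one strictly plurisubharmonic weight implies regularity for every continuous weight.
\end{abstract}
\maketitle

\section{Introduction and main results}

We determine which measures have regular orthogonal polynomials. This section recalls the known criteria and states four results: a necessary and sufficient mass density condition, a solution of a problem of Erd\H{o}s, a version with centers on the support, and a local version for weights.

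Let $\mu$ be a finite positive Borel measure on $\C^n$ whose support $K$ is compact and non-pluripolar. Let $V_K^*$ be the pluricomplex Green function of $K$, and put
\[
 b_k(z)=\sup\{|p(z)|:\deg p\le k,\ \norm p_{L^2(\mu)}\le1\}.
\]
We call $\mu$ \emph{regular} if
\begin{equation}\label{eq:regular}
 \limsup_{k\to\infty}\frac1k\log b_k\le V_K^*\quad\text{on }\C^n.
\end{equation}
For $n=1$ this is the class $\mathbf{Reg}$ of Stahl and Totik: the leading coefficients $\gamma_k$ of the orthonormal polynomials satisfy $\gamma_k^{1/k}\to1/\capa(K)$, where $\capa$ is logarithmic capacity \cite[Sections~3.1--3.2]{ST}. If $K$ is pluriregular, that is, $V_K^*=0$ on $K$, then Hartogs' lemma and the Bernstein--Walsh inequality show that \eqref{eq:regular} is the \emph{Bernstein--Markov property}
\[
 \max_K|p|\le C_\eps e^{\eps\deg p}\norm p_{L^2(\mu)}
 \quad\text{for all polynomials $p$ and all $\eps>0$}.
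\]
This is the usual hypothesis in the asymptotic theory of orthogonal polynomials and Bergman measures; see \cite{BBW,Bloom,BLPW,ST}.

For $r,t>0$, consider the compact set
\[
 G_{r,t}=\{z\in\C^n:\mu(\cl B(z,r))\ge r^t\}.
\]
Criterion $\Lambda^*$ of Stahl and Totik \cite[Section~4.2]{ST} says that a planar measure is regular if $\capa(G_{r,t})\to\capa(K)$ as $r\to0$, for some $t$. Bloom and Levenberg \cite{BL} proved an analogue for pluriregular $K\subset\C^n$. They use centers in $K$ and the Bedford--Taylor capacity $\Capa$ relative to an open ball $\Omega\supset K$. We fix such a ball.

Less was known in the opposite direction. For $K=[0,1]$, regularity implies
\begin{equation}\label{eq:old}
 \capa\{x\in K:\mu(\cl B(x,1/k))\ge e^{-\eta k}\}\longrightarrow\capa(K)
 \quad\text{for every }\eta>0;
\end{equation}
see \cite[Section~4.2]{ST}. The problem of finding a condition on the size of $\mu$ that is both necessary and sufficient is recorded in \cite{Totik,BLPW}, and the conjecture that $\Lambda^*$ is necessary is mentioned in \cite{Piazzon}. Our first theorem solves this problem in every dimension, with no regularity assumption on the support.

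\begin{theorem}\label{thm:main}
The following conditions are equivalent:
\begin{enumerate}
\item $\mu$ is regular;
\item $\lim_{r\to0}\Capa(G_{r,t})=\Capa(K)$ for some $t>0$;
\item $\lim_{r\to0}\Capa(G_{r,t})=\Capa(K)$ for every $t>2n$.
\end{enumerate}
If $n=1$, then $\Capa$ may be replaced by $\capa$. If $K\subset\R^n$, then $t>2n$ may be replaced by $t>n$.
\end{theorem}

The main new implication is (i)$\Rightarrow$(iii). In comparison with \eqref{eq:old}, it keeps the mass $e^{-\eta k}$ and replaces the radius $1/k$ by an exponentially small one.

One step of the proof resembles an argument in Narzillaev's study of weighted extremal functions \cite[Section~3]{Nar}. There the set and the weight are fixed, and only the logarithmic growth $\delta$ varies. A positive value of the Green function is then multiplied by $\delta$, while the contribution of the weight stays bounded. Here we fix the scale $r$ and use polynomials of degree about $\delta\log(1/r)$. A defect $c>0$ in the Green function of $G_{r,t}$ gains a factor $r^{c\delta}$. We pass from plurisubharmonic functions to polynomials by the Ohsawa--Takegoshi theorem, as in Demailly's approximation \cite{Dem}, and this costs a factor $r^{-n}$ independent of $\delta$. For large $\delta$ the gain exceeds the cost, and regularity fails.

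A \emph{carrier} of $\mu$ is a Borel set $A\subset K$ with $\mu(K\setminus A)=0$. Ullman's criterion states that $\mu$ is regular if all carriers have the capacity of $K$; see \cite{Ullman} and \cite[Section~4.1]{ST}. Its converse is false in general. A conjecture of Erd\H{o}s asserts that, for bounded weights on $[-1,1]$, the form \eqref{eq:erdos} of this criterion characterizes regularity; see \cite{BLPW}, and \cite{EF} for background.

\begin{theorem}\label{thm:erdos}
Let $\sigma=\sigma_1\times\dots\times\sigma_n$, where each $\sigma_i$ is a compactly supported measure on $\C$ and, for some $C,\beta>0$,
\[
 \sigma_i(\cl B(\zeta,r))\le Cr^\beta\qquad(\zeta\in\C,\ r>0).
\]
Suppose that $d\mu=w\,d\sigma$ with $w\in L^q(\sigma)$ and $q>1$. Then $\mu$ is regular if and only if $\Capa(A)=\Capa(K)$ for every carrier $A$. If $n=1$, then $\Capa$ may be replaced by $\capa$.

In particular, a measure $w\,dx$ with support $[-1,1]$ and Borel density $w\in L^q$, $q>1$, is regular if and only if
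\begin{equation}\label{eq:erdos}
 \lim_{\eps\to0}\ \inf\bigl\{\capa(\{w>0\}\setminus N):N\text{ Borel},\ |N|<\eps\bigr\}=\frac12.
\end{equation}
\end{theorem}

This proves the conjecture. The theorem applies to Lebesgue measure on compact subsets of $\R^n$ and of $\C^n$. It fails for $q=1$.

In \cite{BL,BLPW,Piazzon} the mass density condition is imposed on the smaller set $K\cap G_{r,t}$. We also decide whether this version is necessary. Call $K$ \emph{thick} if, for some $c>0$,
\[
 \Capa(K\cap\cl B(z,r))\ge c\,(\log(1/r))^{-n}
\]
for all $z\in K$ and all sufficiently small $r$, uniformly in $z$. In the plane this means that $\capa(K\cap\cl B(z,r))\ge r^s$ for some $s$. By the comparison of capacities in \cite{AT}, convex bodies and closures of bounded Lipschitz domains in $\R^n$ or $\C^n$ are thick.

\begin{theorem}\label{thm:centers}
If $K$ is thick, then Theorem~\ref{thm:main} holds with $K\cap G_{r,t}$ in place of $G_{r,t}$. On the other hand, there is a Bernstein--Markov measure with regular support $K\subset\C$ such that
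\[
 \limsup_{r\to0}\capa(K\cap G_{r,t})<\capa(K)\quad\text{for every }t>0.
\]
\end{theorem}

For example, a measure with support $[-1,1]$ is regular exactly when
\[
 \capa\{x\in[-1,1]:\mu([x-r,x+r])\ge r^2\}\longrightarrow\tfrac12.
\]

Finally, let $Q:\C^n\to\R$ be continuous. Define $b_{k,Q}$ as $b_k$, with the normalization $\norm{pe^{-kQ}}_{L^2(\mu)}\le1$. We call $\mu$ \emph{$Q$-regular} if $\limsup k^{-1}\log b_{k,Q}\le V_{K,Q}^*$ on $\C^n$, where $V_{K,Q}$ is the weighted extremal function. On a locally pluriregular set, $Q$-regularity for all $Q$ is the strong Bernstein--Markov property of \cite{BLPW}.

\begin{theorem}\label{thm:weights}
Let $t>2n$, and let $\Psi$ be a continuous function in the Lelong class that is strictly plurisubharmonic near $K$, for instance $\frac12\log(1+\norm z^2)$. The following conditions are equivalent:
\begin{enumerate}
\item $\mu$ is $Q$-regular for every continuous $Q$;
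\item $\mu$ is $\Psi$-regular;
\item $\liminf_{r\to0}\Capa(G_{r,t}\cap\cl B)\ge\Capa(K\cap B)$ for every open ball $B\Subset\Omega$.
\end{enumerate}
\end{theorem}

This is a counterpart for measures of \cite[Theorem~4.2]{Nar}, and we use the gluing construction from that proof.

Section~\ref{sec:prelim} contains the background, and Section~\ref{sec:cap} translates convergence of capacities into a statement about extremal functions. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}. Theorems~\ref{thm:erdos}, \ref{thm:centers}, and~\ref{thm:weights} are proved in Sections~\ref{sec:erdos}, \ref{sec:centers}, and~\ref{sec:weights}.

\section{Preliminaries}\label{sec:prelim}

This section fixes the notation and records two lemmas. Facts quoted without a reference can be found in \cite{BT,GZ,Klimek} and, for the plane, in \cite{Ransford}.

We write $E^r=\bigcup_{z\in E}\cl B(z,r)$, so that $G_{r,t}\subset K^r$. A star denotes upper semicontinuous regularization, and q.e.\ means outside a pluripolar set. The Lelong class $\calL$ consists of the plurisubharmonic functions $u\not\equiv-\infty$ on $\C^n$ with $u\le\log^+\norm z+C_u$. Every pluripolar set lies in $\{\varphi=-\infty\}$ for some $\varphi\in\calL$.

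For a bounded set $E$ and a continuous $Q$, put
\[
 V_{E,Q}=\sup\{u\in\calL:u\le Q\text{ on }E\},\qquad V_E=V_{E,0}.
\]
If $E$ is pluripolar, then $V_{E,Q}=+\infty$ q.e. Otherwise $V_{E,Q}^*\in\calL$, $V_{E,Q}^*=V_{E,Q}$ q.e., and
\begin{equation}\label{eq:qe}
 u\in\calL,\quad u\le Q\text{ q.e. on }E
 \quad\Longrightarrow\quad u\le V_{E,Q}^*\text{ on }\C^n.
\end{equation}

Let $u_j$ be plurisubharmonic on a domain and locally uniformly bounded above. Then $u=(\limsup u_j)^*$ is plurisubharmonic or identically $-\infty$, and $u=\limsup u_j$ q.e. If $u_j$ converges in $L^1_{\mathrm{loc}}$ to a plurisubharmonic function, that function is $u$. We use Hartogs' lemma in the form
\begin{equation}\label{eq:hartogs}
 \limsup_j u_j(z_j)\le u(z)\quad\text{whenever }z_j\to z.
\end{equation}

For a Borel set $E\Subset\Omega$, put
\begin{align*}
 \Capa(E)&=\sup\Bigl\{\int_E(\ddc u)^n:u\in\PSH(\Omega),\ -1\le u\le0\Bigr\},\\
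 h_E&=\sup\{u\in\PSH(\Omega):u\le0,\ u\le-1\text{ on }E\}.
\end{align*}
Both $\Capa$ and $\capa$ are inner regular on Borel sets and unchanged by removal of a pluripolar set. They are continuous along increasing sequences of Borel sets and decreasing sequences of compact sets. For compact $E$, the measure $\nu_E=(\ddc h_E^*)^n$ is supported on $E$, has mass $\Capa(E)$, and does not charge pluripolar sets. Also $h_E^*=h_E$ q.e.

If $E\subset F\Subset\Omega$ are compact, then
\begin{equation}\label{eq:parts}
 \Capa(E)=\int(-h_E^*)\,d\nu_E\le\int(-h_E^*)\,d\nu_F.
\end{equation}
Indeed, let $T$ be a product of $n-1$ factors, each equal to $\ddc h_E^*$ or $\ddc h_F^*$. Since $h_F^*\le h_E^*$, integration by parts \cite{Cegrell} gives
\[
 \int(-h_E^*)\,\ddc h_E^*\wedge T\le\int(-h_F^*)\,\ddc h_E^*\wedge T
 =\int(-h_E^*)\,\ddc h_F^*\wedge T.
\]
Applying this $n$ times proves \eqref{eq:parts}.

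\begin{lemma}\label{lem:alternative}
Let $E$ be bounded and non-pluripolar, and let $u_j\in\calL$. Exactly one of the following holds.
\begin{enumerate}
\item The sequence is locally uniformly bounded above, and $\limsup u_j\le V_{E,Q}^*$ on $\C^n$.
\item Along a subsequence, there are constants $c_j\ge0$ such that $u_j-c_j$ is locally uniformly bounded above and $\limsup(u_j-c_j)>Q$ on a non-pluripolar subset of $E$.
\end{enumerate}
In particular, \textup{(i)} holds whenever $\limsup u_j\le Q$ q.e.\ on $E$.
\end{lemma}
\begin{proof}
The alternatives exclude each other because $V_{E,Q}^*\le Q$ q.e.\ on $E$. Put $M_j=\max_{\cl B(0,1)}u_j$, so that $u_j\le M_j+\log^+\norm z$. If $M_j$ is bounded above and (ii) fails, then $(\limsup u_j)^*\le Q$ q.e.\ on $E$, and \eqref{eq:qe} gives (i).

Suppose that $M_j\to\infty$ along a subsequence. By \eqref{eq:hartogs}, the function $(\limsup(u_j-M_j))^*$ is not identically $-\infty$. Hence $\limsup(u_j-M_j)>-\infty$ q.e. For some integer $L$, this upper limit therefore exceeds $Q-L$ on a non-pluripolar subset of $E$. Then (ii) holds with $c_j=M_j-L$, after finitely many terms are discarded.
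\end{proof}

We need the following case of Ohsawa's version \cite{Ohsawa} of the Ohsawa--Takegoshi theorem \cite{OT}. If $\phi\in\PSH(\C^n)$ and $\phi(a)>-\infty$, there is an entire function $p$ with $p(a)=1$ and
\begin{equation}\label{eq:OT}
 \int_{\C^n}\frac{|p|^2e^{-\phi}}{(1+\norm{z-a}^2)^{n+1}}\,dV\le C_ne^{-\phi(a)}.
\end{equation}

\begin{lemma}\label{lem:polynomial}
Let $v\in\calL$ and $a\in K$, with $v(a)>-\infty$. For every integer $k\ge1$, there is a polynomial $p$ of degree at most $k$ such that $p(a)=1$ and
\[
 |p(z)|\le Cr^{-n}\exp\Bigl(k\sup_{B(z,r)}v-kv(a)\Bigr)
 \qquad(z\in K,\ 0<r\le1).
\]
The constant $C$ depends only on $n$ and the diameter of $K$.
\end{lemma}
\begin{proof}
Apply \eqref{eq:OT} with $\phi=2kv$. The growth of $v$ makes $|p|^2(1+\norm z^2)^{-k-n-1}$ integrable. Monomials are orthogonal for radial weights, and those of degree at least $k+1$ have infinite norm for this one. Hence $p$ is a polynomial of degree at most $k$. The estimate follows from \eqref{eq:OT} and the submean inequality for $|p|^2$ on $B(z,r)$.
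\end{proof}

\section{Convergence of capacities}\label{sec:cap}

We now express the capacity condition through extremal functions. A sequence of bounded sets $E_j$ will be called \emph{$Q$-full} for $K$ if
\[
 \limsup_jV_{E_j,Q}\le V_{K,Q}^*\quad\text{on }\C^n.
\]
Equivalently, $\limsup u_j\le V_{K,Q}^*$ whenever $u_j\in\calL$ and $u_j\le Q$ on $E_j$. For $Q=0$ we say \emph{full}. If $(E_j)$ is not $Q$-full, Lemma~\ref{lem:alternative} gives, along a subsequence, functions $u_j\in\calL$ that are locally uniformly bounded above and satisfy
\begin{equation}\label{eq:witness}
 u_j\le Q\text{ on }E_j,\qquad
 K\cap\{\limsup u_j>Q\}\text{ is non-pluripolar}.
\end{equation}

For subsets of a pluriregular compact set, results like the next lemma are due to Bloom and Levenberg \cite{BL}. We need it for arbitrary $K$ and for sets that may leave $K$.

\begin{lemma}\label{lem:capacity}
Let $K\subset\Omega$ be any non-pluripolar compact set. Let $E_j\subset\Omega$ be compact, and suppose that each neighborhood of $K$ contains all but finitely many $E_j$. The following are equivalent:
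\begin{enumerate}
\item $(E_j)$ is full for $K$;
\item $h_{E_j}^*\to-1$ q.e.\ on $K$;
\item $\Capa(E_j)\to\Capa(K)$.
\end{enumerate}
For $n=1$ they are also equivalent to $\capa(E_j)\to\capa(K)$.
\end{lemma}
\begin{proof}
Write $h_j=h_{E_j}^*$. Continuity along the compact sets $K^s$, $s\downarrow0$, gives $\limsup\Capa(E_j)\le\Capa(K)$, and likewise for $\capa$.

\emph{Equivalence of \textup{(i)} and \textup{(ii)}.}
We may assume that $\Omega=B(0,R)$ and that all $E_j$ lie in $\cl B(0,R')$, with $R'<R$. Put $c=\frac12\log(R/R')$. If $u$ is a competitor for $h_{E_j}$, then $\max\{c(1+u),\log(\norm z/R')\}$ extends to a member of $\calL$ that is nonpositive on $E_j$. Thus $c(1+h_{E_j})\le V_{E_j}$, and (i) implies (ii). If (i) fails, take $u_j$ as in \eqref{eq:witness}, and $M>0$ with $u_j\le M$ on $\Omega$. Then $u_j\le M(1+h_j)$, so (ii) fails.

\emph{From \textup{(ii)} to \textup{(iii)}.}
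We show that, for any Borel set $X\Subset\Omega$,
\begin{equation}\label{eq:lower}
 h_j\to-1\text{ q.e. on }X\quad\Longrightarrow\quad
 \liminf\Capa(E_j)\ge\Capa(X).
\end{equation}
Fix $0<\eps<1$, and let $X_m$ be the subset of $X$ on which $h_j\le-1+\eps$ for all $j\ge m$. If $F\subset X_m$ is compact and $j\ge m$, then $h_j\le(1-\eps)h_F^*$. The comparison principle gives $\Capa(E_j)\ge(1-\eps)^n\Capa(F)$. Since $X_m$ increases to $X$ up to a pluripolar set, \eqref{eq:lower} follows.

\emph{From \textup{(iii)} to \textup{(ii)}.}
Suppose that a subsequence of $h_j$ converges in $L^1_{\mathrm{loc}}$ to $h\in\PSH(\Omega)$. Fix a small $s>0$, and put $\nu=\nu_{K^s}$. Along this subsequence $h_j\to h$ weakly in $L^2(\nu)$. Indeed, by Mazur's lemma, any weak cluster point is the $\nu$-a.e.\ limit of convex combinations of tails. These combinations tend to $h$ in $L^1_{\mathrm{loc}}$, so their upper limit is $h$ q.e., and hence $\nu$-a.e.

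Now \eqref{eq:parts}, applied to $E_j\subset K^s$, gives
\[
 \Capa(K)\le\int(-h)\,d\nu_{K^s}.
\]
As $s\downarrow0$, the functions $h_{K^s}^*$ increase almost everywhere to $h_K^*$. By the Bedford--Taylor convergence theorem, $h\nu_{K^s}\to h\nu_K$ weakly, with supports in a fixed compact set. Hence $\int(1+h)\,d\nu_K\le0$. Since $h\ge-1$, we get $h=-1=h_K^*$ almost everywhere for $\nu_K$. The domination principle gives $h\le h_K^*$. Every subsequence of $(h_j)$ has a convergent subsequence, so $\limsup h_j\le h_K^*$ pointwise. This proves (ii).

\emph{The planar case.}
Suppose (i)--(iii) hold. Then $E_j$ is nonpolar for large $j$, and $V_{E_j}^*\to0$ q.e.\ on $K$. If $V_{E_j}^*\le\eps$ on a compact set $F$, then $V_{E_j}^*\le\eps+V_F$, so $\capa(E_j)\ge e^{-\eps}\capa(F)$. The exhaustion used for \eqref{eq:lower} gives $\capa(E_j)\to\capa(K)$.

Conversely, assume this convergence, and let $\omega_j$ be the equilibrium measure of $E_j$. Every weak cluster point of $(\omega_j)$ is supported on $K$ and has minimal energy there, by lower semicontinuity. Thus $\omega_j$ tends to the equilibrium measure of $K$. Since
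\[
 V_{E_j}^*(z)=\int\log|z-\zeta|\,d\omega_j(\zeta)-\log\capa(E_j)
\]
and the kernel is upper semicontinuous, (i) follows.
\end{proof}

\section{The mass density criterion}\label{sec:main}

We prove both directions of Theorem~\ref{thm:main} for an arbitrary continuous weight $Q$. The irregular points of $K$ are handled by a barrier. The set
\[
 P=\{z\in K:V_{K,Q}^*(z)>Q(z)\}
\]
is pluripolar, and we fix $\varphi\in\calL$ with $\varphi=-\infty$ on $P$ and $\varphi\le Q$ on $K^1$.

\subsection{Necessity}

The next proposition is the central step. It says that a regular measure survives the removal of a set of mass $r^\alpha$, provided that the remainder is thickened by $r$.

\begin{proposition}\label{prop:necessity}
Suppose that $\mu$ is $Q$-regular. Let $\alpha>0$, let $0<r_j\to0$, and let $A_j\subset K$ be Borel sets with $\mu(K\setminus A_j)=O(r_j^\alpha)$. Then the sets $A_j^{r_j}$ form a $Q$-full sequence.
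\end{proposition}
\begin{proof}
Suppose not, and take $u_j$ as in \eqref{eq:witness}. The non-pluripolar set there contains a point $a\in K$ with $\varphi(a)>-\infty$. After passing to a subsequence, we have constants $c,M>0$ such that
\[
 u_j\le Q\text{ on }A_j^{r_j},\qquad
 u_j\le Q+M\text{ on }K^1,\qquad u_j(a)\ge Q(a)+3c.
\]
Choose $\eta\in(0,1)$ with $3c(1-\eta)+\eta(\varphi(a)-Q(a))\ge2c$, and put
\[
 v_j=(1-\eta)u_j+\eta\varphi\in\calL,\qquad
 U=\{z\in\operatorname{int}K^1:\eta(\varphi(z)-Q(z))<-M\}.
\]
The set $U$ is open and contains $P$. For large $j$,
\begin{equation}\label{eq:vj}
 v_j\le Q\text{ on }A_j^{r_j}\cup U,\qquad v_j(a)\ge Q(a)+2c.
\end{equation}

We now choose the growth parameter, the degrees, and a tolerance:
\[
 \delta=\frac{n+\alpha}{c},\qquad
 k_j=\lceil\delta\log(1/r_j)\rceil,\qquad
 \eps=\frac{\alpha}{8\delta}.
\]
The set $K\cap\{V_{K,Q}^*\ge Q+\eps\}$ is a compact subset of $U$. Let $U'\Subset U$ be an open neighborhood of it, and put $F=K\setminus U'$. The functions $k^{-1}\log b_{k,Q}$ belong to $\calL$, since $b_{k,Q}^2$ is the sum of the squared moduli of an orthonormal basis. By regularity and Lemma~\ref{lem:alternative}, they are locally uniformly bounded above. Their regularized upper limit is at most $V_{K,Q}^*$, which is less than $Q+\eps$ on the compact set $F$. Thus \eqref{eq:hartogs} gives
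\begin{equation}\label{eq:BM-F}
 b_{k,Q}\,e^{-kQ}\le e^{2\eps k}\quad\text{on }F
\end{equation}
for all large $k$.

Apply Lemma~\ref{lem:polynomial} to $v_j$, $a$, and $k_j$. Multiply the resulting polynomial by $e^{k_jQ(a)}$, call the product $p_j$, and put $f_j=|p_j|e^{-k_jQ}$. Then $f_j(a)=1$. If $j$ is large and $z\in A_j\cup(K\cap U')$, then $B(z,r_j)\subset A_j^{r_j}\cup U$. By \eqref{eq:vj} and uniform continuity of $Q$ on $K^1$, we have $v_j\le Q(z)+c$ on this ball. Therefore
\begin{equation}\label{eq:small}
 f_j\le Cr_j^{-n}e^{-ck_j}\le Cr_j^{c\delta-n}=Cr_j^\alpha
 \quad\text{on }A_j\cup(K\cap U').
\end{equation}
Here and below, constants are independent of $j$.

Put $m_j=\max_Kf_j\ge1$. Integrating separately over $A_j$ and $K\setminus A_j$ gives
\[
 \norm{f_j}_{L^2(\mu)}^2\le C^2\mu(K)r_j^{2\alpha}+m_j^2\mu(K\setminus A_j)
 \le C'm_j^2r_j^\alpha.
\]
For large $j$, \eqref{eq:small} shows that $m_j$ is attained on $F$. Hence \eqref{eq:BM-F} yields
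\[
 m_j\le e^{2\eps k_j}\norm{f_j}_{L^2(\mu)}
 \le C''r_j^{-\alpha/4}\,m_j\,r_j^{\alpha/2}.
\]
This is impossible as $r_j\to0$.
\end{proof}

\subsection{Sufficiency}

The following argument is based on the Cauchy estimate used in \cite{ST,BL}. The barrier allows us to omit pluriregularity of $K$.

\begin{proposition}\label{prop:sufficiency}
Let $t>0$. If $(G_{r_j,t})$ is $Q$-full for every sequence $r_j\to0$, then $\mu$ is $Q$-regular.
\end{proposition}
\begin{proof}
Suppose not. There are nonzero polynomials $p_k$ with $\deg p_k\le k$ and $\norm{p_ke^{-kQ}}_{L^2(\mu)}\le1$ such that $u_k=k^{-1}\log|p_k|$ violates Lemma~\ref{lem:alternative}(i). Pass to a subsequence and multiply $p_k$ by constants in $(0,1]$. We may then assume that $(u_k)$ is locally uniformly bounded above, and that $u=(\limsup u_k)^*$ exceeds $Q$ on a non-pluripolar subset of $K$. For a sufficiently small $\eta\in(0,1)$, the function $v=(1-\eta)u+\eta\varphi$ satisfies
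\[
 M:=\max_K(v-Q)>0.
\]
Put $v_k=(1-\eta)u_k+\eta\varphi$ and $r_k=e^{-kM/t}$. We claim that
\begin{equation}\label{eq:drop}
 \limsup_k\ \sup_{G_{r_k,t}}(v_k-Q)\le
 M':=\max\Bigl\{\frac M2,\ M-\frac{(1-\eta)M}{t}\Bigr\}<M.
\end{equation}

It is enough to consider points $z_k\in G_{r_k,t}$ that converge, along a subsequence, to some $z\in K$. The ball $\cl B(z_k,r_k)$ has mass at least $e^{-kM}$. It therefore contains a point $z_k'$ with $|p_k(z_k')|\le e^{k(Q(z_k')+M/2)}$. Let $z_k''$ maximize $|p_k|$ on $\cl B(z_k,2/k)$. For large $k$, Cauchy's estimate gives
\[
 |p_k(z_k)|\le|p_k(z_k')|+kr_k|p_k(z_k'')|.
\]
By \eqref{eq:hartogs},
\[
 \limsup u_k(z_k)\le\max\{Q(z)+M/2,\ u(z)-M/t\}.
\]
Together with $\limsup\varphi(z_k)\le\varphi(z)\le Q(z)$, this proves \eqref{eq:drop}.

Choose $M''\in(M',M)$. For large $k$ we have $v_k-M''\le Q$ on $G_{r_k,t}$. Fullness gives $v\le V_{K,Q}^*+M''$ q.e., and hence everywhere. Thus $v\le Q+M''$ on $K\setminus P$, while $v=-\infty$ on $P$. This contradicts the definition of $M$.
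\end{proof}

\begin{theorem}\label{thm:weighted}
If $\mu$ is $Q$-regular and $t>2n$, then $\limsup_{r\to0}V_{G_{r,t},Q}\le V_{K,Q}^*$ on $\C^n$. For $K\subset\R^n$ it suffices that $t>n$. Conversely, this inequality for one $t>0$ implies that $\mu$ is $Q$-regular.
\end{theorem}
\begin{proof}
Put
\begin{equation}\label{eq:Ar}
 A(r)=\{z\in K:\mu(\cl B(z,r/2))\ge r^t\}.
\end{equation}
Cover $K$ by $O(r^{-2n})$ cubes of diameter $r/2$. A cube that meets $K\setminus A(r)$ has mass less than $r^t$. Hence $\mu(K\setminus A(r))=O(r^{t-2n})$. If $K\subset\R^n$, then $O(r^{-n})$ cubes suffice. Since $A(r)^{r/2}\subset G_{r,t}$, Proposition~\ref{prop:necessity} gives the inequality along every sequence $r\to0$. The converse is Proposition~\ref{prop:sufficiency}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $Q=0$ in Theorem~\ref{thm:weighted}, and apply Lemma~\ref{lem:capacity} to $E_j=G_{r_j,t}\subset K^{r_j}$ for an arbitrary sequence $r_j\to0$.
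\end{proof}

\section{Carriers and the conjecture of Erd\H{o}s}\label{sec:erdos}

For the measures in Theorem~\ref{thm:erdos}, the thickening in Proposition~\ref{prop:necessity} can be removed. The reason is the following estimate for averages.

\begin{lemma}\label{lem:average}
Let $\sigma$ be as in Theorem~\ref{thm:erdos}, and let $u\ge0$ be plurisubharmonic on $\C^n$. Let $S_ru(z)$ be the volume average of $u$ over the polydisc with center $z$ and radius $r$. Then
\[
 \int(S_ru-u)\,d\sigma=O(r^\beta)\qquad(r\to0).
\]
\end{lemma}
\begin{proof}
Suppose that all $\sigma_i$ are supported in $B(0,R)\subset\C$. Let $v$ be subharmonic with $0\le v\le M$ on $B(0,R+2)$. Its Riesz measure $\lambda$ satisfies $\lambda(\cl B(0,R+1))\le C_RM$. Disk averages are at most circle averages, so Jensen's formula and Fubini's theorem give, for $r\le1$,
\[
 \int(S_rv-v)\,d\sigma_i
 \le\int_0^r\!\!\int\lambda(\cl B(\zeta,s))\,d\sigma_i(\zeta)\,\frac{ds}s
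 \le C'Mr^\beta.
\]
Now let $u_i$ be obtained from $u$ by averaging in the first $i$ variables, so that $u_0=u$ and $u_n=S_ru$. These functions are nonnegative, plurisubharmonic, and locally bounded uniformly in $r\le1$. Apply the planar estimate to $u_{i-1}$ in the $i$th variable, integrate in the other variables, and sum over $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:erdos}]
Suppose that $\mu$ is regular. We first show that $V_A\le V_K^*$ for every carrier $A$. Let $u\in\calL$ be nonpositive on $A$. Replacing $u$ by $\max\{u,0\}$, we may assume that $u\ge0$ and $u=0$ on $A$. Fix $\eps>0$, and put
\[
 A_r=A\cap\{S_{2r}u\le\eps\}.
\]
Since $S_{2r}u\ge u$ everywhere, Lemma~\ref{lem:average} gives $\sigma(A\setminus A_r)=O(r^\beta)$. By H\"older's inequality, $\mu(K\setminus A_r)=O(r^{\beta(1-1/q)})$. If $z\in A_r$ and $\norm{\zeta-z}\le r$, then
\[
 u(\zeta)\le S_ru(\zeta)\le4^nS_{2r}u(z)\le4^n\eps.
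\]
Proposition~\ref{prop:necessity} gives $u\le V_K^*+4^n\eps$. Letting $\eps\to0$ proves the assertion. In particular, every carrier is non-pluripolar.

Given a carrier $A$, choose increasing compact sets $E_j\subset A$ whose union $E$ is a carrier. If $u_j\in\calL$ and $u_j\le0$ on $E_j$, then $\limsup u_j\le0$ on $E$. By Lemma~\ref{lem:alternative}, $\limsup u_j\le V_E^*\le V_K^*$. Thus $(E_j)$ is full, and Lemma~\ref{lem:capacity} gives $\Capa(A)=\Capa(K)$.

The converse is Ullman's criterion, and we include its short proof. Since $\int b_k^2\,d\mu\le(k+1)^n$, the series $\sum(k+1)^{-n-2}b_k^2$ converges on a carrier $A$. Hence $\limsup k^{-1}\log b_k\le0$ on $A$. If $\Capa(A)=\Capa(K)$, then $A$ contains a full sequence of compact sets by Lemma~\ref{lem:capacity}, so $V_A^*\le V_K^*$. Lemma~\ref{lem:alternative} now gives \eqref{eq:regular}. For $n=1$, both directions apply equally to $\capa$.

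It remains to identify \eqref{eq:erdos} with the condition on carriers. Put $S=\{w>0\}$. Every carrier contains $S$ up to a Lebesgue null set, so \eqref{eq:erdos} implies that it has capacity $1/2$. If \eqref{eq:erdos} fails, there are $c<1/2$ and Borel sets $N_j$ with $|N_j|<2^{-j}$ and $\capa(S\setminus N_j)\le c$. Then
\[
 \bigcup_m\bigcap_{j\ge m}(S\setminus N_j)
\]
is a carrier. It is an increasing union of sets of capacity at most $c$, so its capacity is at most $c$.
\end{proof}

A construction of a familiar kind shows that $q>1$ is needed. We use the subadditivity inequality \cite[Theorem~5.1.4]{Ransford}: if $X=\bigcup X_i$ is a countable union of planar Borel sets and has diameter at most $2$, then
\begin{equation}\label{eq:subadd}
 \frac1{\log(2/\capa(X))}\le\sum_i\frac1{\log(2/\capa(X_i))}.
\end{equation}
For each $j\ge1$ and each $x\in2^{-j}\mathbb Z\cap[-1,1)$, spread the mass $4^{-j}$ uniformly over $[x,x+e^{-8^j}]$. The sum is a finite absolutely continuous measure with support $[-1,1]$. It is regular, because $[-1,1]\subset G_{r,3}$ for small $r$. By \eqref{eq:subadd}, it has a carrier of capacity at most $2e^{-3/2}<1/2$.

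\section{Centers on the support}\label{sec:centers}

We first show that, on a thick set, an inequality on $K\cap\cl B(z,r)$ gives a definite gain on the whole ball. We then construct the example in Theorem~\ref{thm:centers}.

\begin{lemma}\label{lem:thick}
Let $K$ be thick. There is $\theta\in(0,1)$ with the following property. For every sufficiently small $\rho>0$ there is $r(\rho)>0$ such that, if $z\in K$, $r<r(\rho)$, $M>0$, and $u\in\PSH(B(z,\rho))$, then
\[
 u\le M,\quad u\le0\text{ on }K\cap\cl B(z,r)
 \quad\Longrightarrow\quad u\le(1-\theta)M\text{ on }\cl B(z,r).
\]
Moreover, $K$ is pluriregular.
\end{lemma}
\begin{proof}
Assume that $K^\rho\subset\Omega$. Apply \eqref{eq:parts} in the ball $B(z,\rho)$, with $E=K\cap\cl B(z,r)$ and $F=\cl B(z,2r)$. Shrinking the ambient ball increases capacity, so the left side is at least $c(\log(1/r))^{-n}$. The measure $\nu_F$ is uniformly distributed on $\partial F$. Its mass is $c_n(\log(\rho/2r))^{-n}$, which is at most $2c_n(\log(1/r))^{-n}$ for $r<r(\rho)$. Thus the mean of $-h_E^*$ on $\partial F$ is at least $c/(2c_n)$.

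Since $h_E^*$ is subharmonic and nonpositive, the Poisson inequality gives $h_E^*\le-\theta$ on $\cl B(z,r)$, with $\theta$ depending only on $c$ and $n$. The first assertion follows from $u\le M(1+h_E^*)$.

Applying it to the competitors for $V_K$ gives $V_K^*(z)\le(1-\theta)\sup_{B(z,\rho)}V_K^*$. Letting $\rho\to0$ shows that $V_K^*(z)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:centers}]
Since $K\cap G_{r,t}\subset G_{r,t}\subset K^r$, convergence of the capacities of the smaller sets implies regularity by Theorem~\ref{thm:main}.

Conversely, let $K$ be thick and $\mu$ regular. Let $t>2n$, or $t>n$ if $K\subset\R^n$. By Lemma~\ref{lem:capacity}, we must show that $E_j=K\cap G_{r_j,t}$ is full whenever $r_j\to0$. Otherwise take $u_j$ as in \eqref{eq:witness}, and put
\[
 M=\limsup_j\max_Ku_j\in(0,\infty).
\]
Fix $\eps>0$, and choose a small $\rho$ with $V_K^*\le\eps$ on $K^\rho$. Then $u_j\le M+2\eps$ on $K^\rho$ for large $j$. If $z$ belongs to the set $A(r_j)$ in \eqref{eq:Ar}, then $K\cap\cl B(z,r_j/2)\subset E_j$. Lemma~\ref{lem:thick} therefore gives
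\[
 u_j\le(1-\theta)(M+2\eps)\quad\text{on }A(r_j)^{r_j/2}
\]
for large $j$. These sets form a full sequence, as in the proof of Theorem~\ref{thm:weighted}. By \eqref{eq:hartogs} and pluriregularity, $M\le(1-\theta)(M+2\eps)$. This is false for small $\eps$.

For the example, put $a_{j,l}=(1-1/j)e^{2\pi il/j}$ for $j\ge2$ and $1\le l\le j$. Let $D_{j,l}$ be the closed disk with center $a_{j,l}$ and radius $2e^{-j^4}$. Spread the mass $e^{-\sqrt j}$ uniformly over each $D_{j,l}$, and let $\mu$ be the sum. Its support $K$ is the union of these disks and the unit circle. Thus $V_K=\log^+|z|$ and $\capa(K)=1$.

Let $p=\sum_{m=0}^kc_mz^m$ with $k\ge1$, and take $j=k+1$. The submean inequality and the discrete Parseval identity give
\[
 e^{\sqrt j}\norm p_{L^2(\mu)}^2\ge\sum_{l=1}^j|p(a_{j,l})|^2
 =j\sum_{m=0}^k|c_m|^2(1-1/j)^{2m}
 \ge e^{-2}j\sum_{m=0}^k|c_m|^2\ge e^{-2}\max_K|p|^2.
\]
Hence $\mu$ has the Bernstein--Markov property.

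If $|z|=1$, then $\cl B(z,r)$ meets $D_{j,l}$ only for $j\ge1/(2r)$. Its mass is therefore at most $\sum_{j\ge1/(2r)}je^{-\sqrt j}$, which is $o(r^t)$ for every $t$. Consequently $K\cap G_{r,t}\subset\bigcup D_{j,l}$ for small $r$. Since $\sum_{j\ge2}j^{-3}<1/4$, inequality \eqref{eq:subadd} bounds the capacity of this union by $2e^{-4}<1$.
\end{proof}

\section{Strictly plurisubharmonic weights}\label{sec:weights}

Theorem~\ref{thm:weighted} turns weighted regularity of $\mu$ into a property of the sets $G_{r,t}$, which do not depend on the weight. We can therefore localize it by gluing plurisubharmonic functions.

\begin{proof}[Proof of Theorem~\ref{thm:weights}]
Clearly (i) implies (ii). Fix a sequence $r_j\to0$, and write $G_j=G_{r_j,t}$.

Assume (ii). Let $B\Subset\Omega$ be an open ball, and put $E_j=G_j\cap\cl B$. For $a\in K\cap B$, choose $c,\rho>0$ such that $B(a,2\rho)\subset B$ and $\Psi-c\norm{z-a}^2$ is plurisubharmonic on $B(a,2\rho)$. Given a competitor $u$ for $h_{E_j}$, we follow \cite[Theorem~4.2]{Nar} and set
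\[
 W=\max\{\Psi,\ \Psi-c\norm{z-a}^2+c\rho^2(1+u)\}
 \quad\text{on }B(a,2\rho),
\]
with $W=\Psi$ elsewhere. We have $W=\Psi$ where $\norm{z-a}\ge\rho$, so $W\in\calL$. Also $W=\Psi$ on $G_j$. Taking the supremum over $u$ gives
\[
 V_{G_j,\Psi}(a)\ge\Psi(a)+c\rho^2(1+h_{E_j}(a)).
\]
By Theorem~\ref{thm:weighted}, $h_{E_j}(a)\to-1$ whenever $V_{K,\Psi}^*(a)\le\Psi(a)$. Hence $h_{E_j}^*\to-1$ q.e.\ on $K\cap B$, and \eqref{eq:lower} proves (iii).

Assume (iii). For a fixed center, the capacity of $K\cap\cl B$ is monotone in the radius. Thus $\Capa(K\cap B)=\Capa(K\cap\cl B)$ for all but countably many radii. Choose a countable base of $\Omega$ consisting of such balls $B\Subset\Omega$. The sets $G_j\cap\cl B$ eventually lie in every neighborhood of $K\cap\cl B$, so (iii) gives $\Capa(G_j\cap\cl B)\to\Capa(K\cap\cl B)$. Consequently,
\begin{equation}\label{eq:local}
 h_{G_j\cap\cl B}^*\to-1\quad\text{q.e. on }K\cap B.
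\end{equation}
This follows from Lemma~\ref{lem:capacity} if $K\cap\cl B$ is non-pluripolar, and is vacuous otherwise.

Suppose that $(G_j)$ is not $Q$-full for some continuous $Q$, and take $u_j$ as in \eqref{eq:witness}. There is $M>0$ such that, for every ball $B$ in the base,
\[
 u_j\le\max_{\cl B}Q+M\bigl(1+h_{G_j\cap\cl B}^*\bigr)\quad\text{on }\Omega.
\]
By \eqref{eq:local}, $\limsup u_j\le\max_{\cl B}Q$ q.e.\ on $K\cap B$. The base is countable and $Q$ is continuous, so $\limsup u_j\le Q$ q.e.\ on $K$. This contradicts \eqref{eq:witness}. Proposition~\ref{prop:sufficiency} now gives (i).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} H.~Alexander and B.~A.~Taylor, \emph{Comparison of two capacities in $\C^n$}, Math. Z. \textbf{186} (1984), 407--417.

\bibitem{BT} E.~Bedford and B.~A.~Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. \textbf{149} (1982), 1--40.

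\bibitem{BBW} R.~Berman, S.~Boucksom, and D.~Witt Nystr\"om, \emph{Fekete points and convergence towards equilibrium measures on complex manifolds}, Acta Math. \textbf{207} (2011), 1--27.

\bibitem{Bloom} T.~Bloom, \emph{Orthogonal polynomials in $\C^n$}, Indiana Univ. Math. J. \textbf{46} (1997), 427--452.

\bibitem{BL} T.~Bloom and N.~Levenberg, \emph{Capacity convergence results and applications to a Bernstein--Markov inequality}, Trans. Amer. Math. Soc. \textbf{351} (1999), 4753--4767.

\bibitem{BLPW} T.~Bloom, N.~Levenberg, F.~Piazzon, and F.~Wielonsky, \emph{Bernstein--Markov: a survey}, Dolomites Res. Notes Approx. \textbf{8} (2015), 75--91.

\bibitem{Cegrell} U.~Cegrell, \emph{The general definition of the complex Monge--Amp\`ere operator}, Ann. Inst. Fourier \textbf{54} (2004), 159--179.

\bibitem{Dem} J.-P.~Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. \textbf{1} (1992), 361--409.

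\bibitem{EF} P.~Erd\H{o}s and G.~Freud, \emph{On orthogonal polynomials with regularly distributed zeros}, Proc. London Math. Soc. (3) \textbf{29} (1974), 521--537.

\bibitem{GZ} V.~Guedj and A.~Zeriahi, \emph{Degenerate Complex Monge--Amp\`ere Equations}, European Mathematical Society, 2017.

\bibitem{Klimek} M.~Klimek, \emph{Pluripotential Theory}, Oxford University Press, 1991.

\bibitem{Nar} N.~Kh.~Narzillaev, \emph{Weighted regularity and plurithinness in $\C^n$}, arXiv:2609.23530 (2026).

\bibitem{Ohsawa} T.~Ohsawa, \emph{On the extension of $L^2$ holomorphic functions II}, Publ. Res. Inst. Math. Sci. \textbf{24} (1988), 265--275.

\bibitem{OT} T.~Ohsawa and K.~Takegoshi, \emph{On the extension of $L^2$ holomorphic functions}, Math. Z. \textbf{195} (1987), 197--204.

\bibitem{Piazzon} F.~Piazzon, \emph{Some results on the rational Bernstein--Markov property in the complex plane}, Comput. Methods Funct. Theory \textbf{17} (2017), 405--443.

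\bibitem{Ransford} T.~Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, 1995.

\bibitem{ST} H.~Stahl and V.~Totik, \emph{General Orthogonal Polynomials}, Cambridge University Press, 1992.

\bibitem{Totik} V.~Totik, \emph{Orthogonal polynomials}, Surv. Approx. Theory \textbf{1} (2005), 70--125.

\bibitem{Ullman} J.~L.~Ullman, \emph{On the regular behaviour of orthogonal polynomials}, Proc. London Math. Soc. (3) \textbf{24} (1972), 119--148.

\end{thebibliography}

\end{document}
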